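\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\title{Waiting time and the onset of physical vacuum\\ for general data in gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional isentropic Euler equations with a vacuum boundary for every adiabatic exponent $\ga>1$, without self-similarity or smallness. Suppose that the data are smooth, the sound speed vanishes linearly, and the first singularity is a H\"older continuous gradient blowup at the boundary. We prove that the solution continues past the blowup, with a moving boundary that satisfies the physical vacuum condition. The waiting time and the leading order motion of the boundary are explicit, and the flow is asymptotically self-similar. An explicit condition on the data decides whether the singular point emits a weak discontinuity or a shock. For $\ga<3$ both occur for open sets of data. We also prove that a sound speed of order $x^\alpha$, $0<\alpha<1$, with a smooth velocity changes into a physical vacuum instantaneously. The shock-free solutions are unique among bounded entropy solutions.
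\end{abstract}

\section{Introduction}

The motion of an isentropic polytropic gas on the line is described by the compressible Euler equations
\be\label{Euler}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=0,\qquad p=\tfrac{\ga-1}{\ga}\rho^\ga,
\ee
for the density $\rho\ge0$ and the velocity $u$. We allow any $\ga>1$. In terms of the enthalpy $h=\rho^{\ga-1}$, the sound speed is $c=\sqrt{(\ga-1)h}$, and smooth flows satisfy
\be\label{Eulerh}
h_t+uh_x+(\ga-1)hu_x=0,\qquad u_t+uu_x+h_x=0 .
\ee
The gas lies to the right of a vacuum boundary $x=b(t)$:
\be\label{BC}
\rho>0\ \text{ for }x>b(t),\qquad \rho=0\ \text{ for }x\le b(t),\qquad \dot b(t)=u(t,b(t)),\qquad b(0)=0 .
\ee
The data $(u_0,c_0)$ are given at $t=0$. By Galilean invariance we take $u_0(0)=0$. A \emph{classical solution} is one for which $b\equiv0$ and $(u,c)$ is $C^1$ up to $x=0$. An \emph{entropy solution} is a bounded pair $(\rho,u)$ that satisfies \eqref{Euler} and
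\[
\big(\tfrac12\rho u^2+\tfrac1\ga\rho^\ga\big)_t+\big(\tfrac12\rho u^3+\rho^\ga u\big)_x\le0
\]
in the weak sense, initial data included.

The boundary is a physical vacuum if
\be\label{PVB}
0<h_x(t,b(t))<\infty .
\ee
Under this condition the free boundary problem is locally well-posed \cite{CS,IT,JM09}. If instead $c_0\sim x$, a classical solution exists for a short time, but in general not for all time \cite{LY,JM,Serre}. Jang and Masmoudi \cite{JM} conjectured that such a boundary waits, then starts to move and satisfies \eqref{PVB}. For other rates $c_0\sim x^\alpha$ they suggested an instantaneous change to \eqref{PVB}.

Both phenomena are known for self-similar flows. Jenssen \cite{Jenssen} treated pure power data and found instantaneous changes, with and without a shock. Jang, Liu and Masmoudi \cite{JLM1} constructed self-similar waiting time solutions for $1<\ga<3$ and every similarity exponent $\mu\in(0,1)$. These are simple waves until the boundary moves, and afterwards they carry a weak discontinuity along a sonic curve. In \cite{JLM2} the same authors proved, for $1<\ga<3$ and $\mu\ge\frac12$, that a finite-codimensional set of nearby data leads to the same H\"older continuous gradient blowup. That analysis ends at the blowup time, and the continuation is left there as an open problem. For $\ga=2$, exact solutions with piecewise smooth data were studied in \cite{Camassa}.

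The purpose of this article is to solve the continuation problem for smooth data with $c_0\sim x$, for all $\ga>1$ and with no closeness to a self-similar profile. The boundary behaves as conjectured. The interior need not behave as in \cite{JLM1}: for $\ga<3$, arbitrarily small perturbations turn the weak discontinuity into a shock, which we construct. We also prove the instantaneous change for non-self-similar data with $0<\alpha<1$.

\section{Hodograph equations and the main result}

\subsection{Riemann invariants and hodograph equations}

Put
\[
\theta=\frac{\ga-1}{2},\qquad m=\frac{\ga+1}{2(\ga-1)}>\frac12 .
\]
Then $2m-1=1/\theta$, and $m>1$ exactly when $\ga<3$. The Riemann invariants $z=u-c/\theta$ and $w=u+c/\theta$ satisfy $z_t+\la_1z_x=0$ and $w_t+\la_2w_x=0$, where
\[
\la_1=u-c=\theta\big((m-1)w+mz\big),\qquad \la_2=u+c=\theta\big(mw+(m-1)z\big).
\]
We write $S=w-z$, so that $\la_2-\la_1=\theta S$ and $h=\theta S^2/8$.

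Label the 1-characteristics by $r=-z$ and the 2-characteristics by a parameter $a$, so that $w=w(a)$. Then $t$ and $x$ solve the linear system
\be\label{hodo}
x_a=\la_1t_a,\qquad x_r=\la_2t_r,
\ee
whose compatibility condition is the Euler--Poisson--Darboux equation
\be\label{EPD}
S\,t_{ar}+m\big(t_a+w'(a)t_r\big)=0 .
\ee
Conversely, a solution of \eqref{hodo} has Jacobian $\theta St_at_r$. Where this is nonzero, it defines a solution of \eqref{Eulerh}. The 1-characteristics are then graphs $x=Y(t,r)$, and
\be\label{grad}
Y_t=\la_1,\qquad Y_r=\theta St_r,\qquad z_x=-\frac1{\theta St_r},\qquad w_x=-\frac{w'(a)}{\theta St_a}.
\ee

\subsection{The data and the waiting time}

We write $\varphi=\cO(x^\la)$ if $\varphi$ is smooth for small $x>0$ and $(x\pa_x)^k\varphi=O(x^\la)$ for every $k\ge0$. The symbol $\cO(x^{\la+})$ means $\cO(x^{\la+\ep})$ for some $\ep>0$. We say that $\varphi$ \emph{has an expansion} if there are real numbers $\varphi_i$ and exponents $e_i\uparrow\infty$ with $\varphi-\sum_{i<n}\varphi_ix^{e_i}=\cO(x^{e_n})$ for all $n$. Functions that are $C^\infty$ up to $x=0$ have expansions, and so do the data in \cite{JLM1}. We assume that $w_0$ and $z_0$ have expansions, and that for some $0<\alpha\le1$
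\be\label{H}
w_0=Wx^\alpha+\cO(x^{\alpha+}),\qquad z_0=Zx^\alpha+\cO(x^{\alpha+}),\qquad Z<W,\quad Z<0 .
\ee
The inequality $Z<W$ says that $c_0\sim x^\alpha$. For $\alpha=1$ the inequality $Z<0$ is necessary for blowup at the boundary, as we check in Section \ref{S:proof}.

For small $r\ge0$ define $X(r)$ and $f(r)$ by $z_0(X(r))=-r$ and $f(r)=w_0(X(r))$. The transition is governed by the function
\be\label{calT}
\cT(r)=\frac1\theta\int_0^1\Big[(1-s)\Big(1+\frac{f(rs)}r\Big)\Big]^{m-1}X'(rs)\,ds .
\ee
By Taylor's formula, $X$, $f$ and $\cT$ have expansions. Let $T=\cT(0+)$. We say that the data are of \emph{finite type} if the expansion of $\cT-T$ has a nonzero term:
\be\label{type}
\cT(r)=T+\kappa r^\nu+\cO(r^{\nu+}),\qquad \kappa\ne0,\quad \nu>0 .
\ee
If $\alpha<1$, this always holds, with $T=0$, $\nu=\frac1\alpha-1$ and $\kappa>0$. If $\alpha=1$, then
\be\label{T}
T=\frac1{\theta|Z|}\int_0^1\big[(1-s)(1-sW/Z)\big]^{m-1}ds>0 .
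\ee
With $B$ the Beta function, we set
\be\label{consts}
\tau_*=\frac{\kappa}{\nu B(\nu,m)},\qquad g_*=\frac{B(m,m)}{B(m+\nu,m)}\,\tau_*=\frac{\Gamma(2m+\nu)}{\Gamma(2m)\Gamma(1+\nu)}\,\kappa .
\ee

\subsection{The main result}

The solutions are constructed in domains of determinacy
\[
\mathcal D=\{0\le t\le T_1,\ x\le\mathcal C(t)\},
\]
where $T_1>T$ and $x=\mathcal C(t)>0$ is a 1-characteristic.

\begin{theorem}\label{main}
Let $\ga>1$, and let the data satisfy \eqref{H} with $\alpha=1$ and be of finite type. If $\kappa<0$, there is no classical solution on $[0,T)\times[0,\infty)$. If $\kappa>0$, then in some domain $\mathcal D$ there is an entropy solution of \eqref{Euler}, \eqref{BC} with $b(t)=0$ for $t\le T$ and
\be\label{b}
b(t)=-\frac{\nu}{1+\nu}\,g_*^{-1/\nu}(t-T)^{1+1/\nu}(1+o(1))\qquad\text{as }t\downarrow T .
\ee
It has the following properties.
\begin{enumerate}
\item For $t<T$ it is classical and $|u|+c\le Cx^{1/(1+\nu)}$. As $t\uparrow T$, $z_x(t,0)\to-\infty$.
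\item The physical vacuum condition \eqref{PVB} holds for $T<t\le T_1$.
\item Suppose that for some $C$ and all small $x>0$
\be\label{NS}
w_0'(x)\ge-Cx^{m-1},
\ee
which is automatic if $\ga\ge3$. Then the solution is continuous. The pair $(u,h)$ is $C^\infty$ in the gas and up to the moving boundary, except on one 2-characteristic issuing from $(T,0)$, across which it is locally Lipschitz.
\item Suppose that \eqref{NS} fails, so that the leading term of $w_0$ is a negative multiple of $x^j$ with $1\le j<m$. Then the solution has exactly one shock. It is a Lax 2-shock issuing from $(T,0)$, with strength comparable to
\[
(t-T)^{\frac{j(m+\nu-1)}{\nu(m-j)}} .
\]
For $t>T$, $(u,h)$ is $C^N$ on each side of the shock and up to the boundary. Here $N\ge1$ may be prescribed, and $T_1$ may depend on it. No continuous solution that is locally Lipschitz in $\{\rho>0\}$ exists beyond time $T$.
\item As $\varrho\to0$, the functions $\varrho^{-1}(u,c)(T+\varrho^\nu t,\varrho^{1+\nu}x)$ converge to a self-similar waiting time solution, locally uniformly in its gas region. For $\ga<3$ the limit is a solution of \cite{JLM1} with $\mu=\nu/(1+\nu)$.
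\end{enumerate}
\end{theorem}

The hypotheses on $\cT$ can be replaced by a description of the first singularity.

\begin{corollary}\label{cor}
Let $\ga>1$, and let $u_0,c_0$ have expansions (for instance, be $C^\infty$), with $c_0'(0)>0$. Suppose that there is a classical solution on $[0,T')\times[0,\infty)$, $T'<\infty$, whose gradient at $x=0$ is unbounded as $t\uparrow T'$. Suppose also that $|u|+c\le Cx^\ep$ for some $\ep>0$, all $t<T'$ and all small $x$. Then \eqref{H} and \eqref{type} hold with $T=T'$ and $\kappa>0$, so the solution continues as in Theorem \ref{main}. If the data are analytic at $x=0$, then $Cx^\ep$ may be replaced by any function of $x$ that tends to zero with $x$.
\end{corollary}

\begin{theorem}\label{instant}
Let $\ga>1$, and let the data satisfy \eqref{H} with $0<\alpha<1$ and $W>0$. (The last condition holds whenever $u_0=o(c_0)$, in particular for smooth $u_0$.) Then in some domain $\mathcal D$ there is a continuous entropy solution of \eqref{Euler}, \eqref{BC} that satisfies \eqref{PVB} for all $0<t\le T_1$. It obeys \eqref{b} with $T=0$ and $\nu=\frac1\alpha-1$, and it has the regularity stated in Theorem \ref{main}(3).
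\end{theorem}

\begin{theorem}\label{unique}
Take the solution of Theorem \ref{main}(3) or Theorem \ref{instant}. Suppose that it extends to $\{0\le t\le T_1,\ x\ge\mathcal C(t)\}$ as a bounded Lipschitz solution of \eqref{Eulerh}. Then every entropy solution on $[0,T_1]\times\mathbb R$ with the same data has the same density and momentum almost everywhere.
\end{theorem}

The proofs solve \eqref{hodo} in two regions. Section \ref{S:ext} treats the \emph{exterior} region, where the 2-characteristics come from the initial line. Section \ref{S:int} treats the \emph{interior} region, where they come from the moving boundary. The representation formulas are classical ones of Riemann and Poisson (see \cite{CF,LPT}), and the idea of fixing a shoreline by a hodograph transformation goes back to Carrier and Greenspan \cite{CG}. The work lies in controlling the Jacobian at the corner of the hodograph domain, which represents the whole waiting segment. When \eqref{NS} fails, the exterior solution folds near the sonic curve, and in Section \ref{S:shock} we join the two regions by a shock. For shock development away from vacuum see \cite{Lebaud,BDSV}. Section \ref{S:proof} completes the proofs. Uniqueness uses the relative energy method \cite{Dafermos}, which was applied to vacuum problems in \cite{LXZ,GJW}. Here an additional argument is needed, because the available lower bound for $u_x$ is not integrable in time.

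We end the section with two remarks.

\begin{remark}
For smooth data,
\[
\cT'(0)=\frac1\theta\int_0^1\big[(1-s)(1+f'(0)s)\big]^{m-1}\Big(sX''(0)+\frac{(m-1)X'(0)f''(0)s^2}{2(1+f'(0)s)}\Big)ds .
\]
So $\nu=1$ on a $C^2$-open and dense set of data satisfying \eqref{H}, and the transition with $b\sim-(t-T)^2$ takes place on the open set $\cT'(0)>0$. For $\ga<3$ it is shock-free if $W>0$, and it produces a shock of strength $(t-T)^{(\ga+1)/(3-\ga)}$ if $W<0$. The data of \cite{JLM1,JLM2} lie on the threshold $W=0$. For a gas initially at rest, $f(r)=r$ and $T=B(\frac12,m)/(2c_0'(0))$, and $\kappa>0$ means that the first nonzero nonlinear Taylor coefficient of $c_0$ is negative.
\end{remark}

\begin{remark}
We do not prove uniqueness in the case of Theorem \ref{main}(4), and we do not describe flows in which an earlier shock reaches the vacuum. The data in \cite{JLM2} may have remainders of finite smoothness, whereas we require expansions. For data of infinite type, \eqref{PVB} can fail at times arbitrarily close to $T$; see Remark \ref{R:flat}.
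\end{remark}

From now on $r_0$ is small, implicit constants depend on $\ga$ and the data, and $\ep>0$ is an exponent that may decrease from line to line. The hypotheses of Theorem \ref{main}(3) and Theorem \ref{instant} are called the \emph{shock-free cases}.

\section{Connection from the initial line to the sonic curve}\label{S:ext}

\subsection{Riemann's formula}

Let $\nu_0=\frac1\alpha-1$ and $f_1=-W/Z>-1$. By \eqref{H},
\[
X'(r)=X_1r^{\nu_0}(1+\cO(r^{0+})),\qquad f(r)=f_1r+\cO(r^{1+}),
\]
with $X_1>0$. In particular
\be\label{comp}
f(y)+r\asymp r\qquad\text{for }0\le y\le r\le r_0 .
\ee
Give the 2-characteristic through $(0,X(a))$ the label $a$. Thus $w=f(a)$ and $S=f(a)+r$, where $0<a\le r\le r_0$. Define
\be\label{Riemann}
t(a,r)=S^{-m}\int_a^rF(\zeta)G(y)\,dy,\qquad x(a,r)=X(r)-\int_a^r(\la_1t_a)(a',r)\,da',
\ee
where $F={}_2F_1(m,1-m;1;\cdot)$ and
\[
1-\zeta=\frac{(f(a)+y)(f(y)+r)}{(f(a)+r)(f(y)+y)},\qquad G(y)=\frac1\theta(f(y)+y)^{m-1}X'(y).
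\]
By \eqref{comp}, $\zeta$ stays in a compact subset of $(-\infty,1)$, where $F$ is smooth. Let $t^0$ be the function \eqref{Riemann} for $f=f_1r$ and $X'=X_1r^{\nu_0}$. It is homogeneous of degree $\nu_0$. We also use the operator
\[
\cL\psi(r)=\theta\Big(r\psi(r)+(m-1)\int_0^r\psi\Big).
\]

\begin{lemma}\label{L:ext}
The functions \eqref{Riemann} solve \eqref{hodo}, with $(t,x)=(0,X(r))$ on $a=r$. For all $i,k\ge0$,
\be\label{crude}
|(a\pa_a)^i(r\pa_r)^kt|\le C_{ik}r^{\nu_0},\qquad |(a\pa_a)^i(r\pa_r)^k(t-t^0)|\le C_{ik}r^{\nu_0+\ep}.
\ee
The functions $t,t_r,x$ extend continuously to $a=0<r$, and $|x|\lesssim r$. The trace $\tau(r)=t(0,r)$ has an expansion, and
\be\label{xext}
x+\theta mr\,t=\cL\tau(r)+\theta(m-1)\int_0^af(a')t_a(a',r)\,da' .
\ee
\end{lemma}

\begin{proof}
As a function of $w=f(a)$ and $r$, $\zeta$ satisfies $\zeta_w\zeta_r=-\zeta(1-\zeta)S^{-2}$ and $\zeta_{wr}=(2\zeta-1)S^{-2}$. The hypergeometric equation $\zeta(1-\zeta)F''+(1-2\zeta)F'=m(1-m)F$ therefore gives
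\[
\pa_a\pa_rF(\zeta)=m(m-1)f'(a)S^{-2}F(\zeta).
\]
Since $\zeta=0$ for $y=a$ and for $y=r$, the function $S^mt$ solves the same equation, and this is \eqref{EPD}. On $a=r$ we have $t_r=-t_a=X'/(\theta S)$. So the closed form $\la_1t_a\,da+\la_2t_r\,dr$ restricts to $dX$ there, and $x$ is its primitive.

Consider the logarithms of the four factors in $1-\zeta$. By \eqref{comp}, their derivatives of positive order with respect to $a\pa_a,y\pa_y,r\pa_r$ are bounded on $a\le y\le r$. Replacing $f$ by its linear part changes these logarithms and their derivatives by $O(r^\ep)$. Also $G$ is a constant times $y^{m-1+\nu_0}(1+\cO(y^{0+}))$, which is integrable. Differentiating \eqref{Riemann} gives \eqref{crude}, and dominated convergence gives the continuity of $t$ and $t_r$. With $\varphi(y)=f(y)/y$,
\[
\tau(r)=\frac1\theta\int_0^1F\Big(\frac{(1-s)\varphi(rs)}{1+\varphi(rs)}\Big)\big[s(1+\varphi(rs))\big]^{m-1}X'(rs)\,ds,
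\]
which has an expansion by Taylor's formula.

Put $P=S^mt_r$ and $Q=-S^mt_a$. Equation \eqref{EPD} gives
\be\label{PQ}
P_a=\frac{mQ}S,\qquad Q(a,r)=G(a)+mf'(a)\int_a^r\frac{P}{S}(a,s)\,ds .
\ee
Since $|P|\lesssim r^{m-1+\nu_0}$, it follows that $\int_0^r|t_a|\,da\lesssim r^{\nu_0}$. This gives the claims on $x$. Letting $a\to0$ in $x_r=\la_2t_r$, we find $x(0,r)=-\theta(m-1)\int_0^rs\tau'(s)\,ds$, which is \eqref{xext} for $a=0$. Finally, $\pa_a(x+\theta mrt)=\theta(m-1)f t_a$.
\end{proof}

The image of $a=0$ is the \emph{sonic curve}. The next lemma relates it to $\cT$. The entropy in its proof has the same algebraic form as the kernel of \cite{LPT}, but is used outside the support of that kernel.

\begin{lemma}\label{L:entropy}
(i) If \eqref{type} holds, then $\tau=T+\tau_*r^\nu+\cO(r^{\nu+})$.

(ii) Let $\alpha=1$, and suppose that there is a classical solution on $[0,T')\times[0,\infty)$. Then for $0<R\le r_0$ and $t<T'$,
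\be\label{balance}
\int_0^{Y(t,R)}\big[(w+R)(z+R)\big]^{m-1}dx=\theta R^{2m-1}\big(\cT(R)-t\big),
\ee
where $Y(\cdot,R)$ is its 1-characteristic through $(0,X(R))$. In this integral $w+R\asymp R$.
\end{lemma}

\begin{proof}
For $z>-R$ let
\[
\eta=[(w+R)(z+R)]^{m-1},\qquad \Phi=(\la_1-\theta(z+R))\eta=(\la_2-\theta(w+R))\eta .
\]
Then $\Phi_z=\la_1\eta_z$ and $\Phi_w=\la_2\eta_w$. By \eqref{calT}, $\int_0^{X(R)}\eta(w_0,z_0)\,dx=\theta R^{2m-1}\cT(R)$.

(i) By \eqref{hodo}, the form
\[
\eta\,dx-\Phi\,dt=\theta\eta\big[(z+R)t_a\,da+(w+R)t_r\,dr\big]
\]
is closed. Integrate it around the triangle $a_0\le a\le r\le R'$ and let $R'\uparrow R$. The side $r=R'$ contributes $O((R-R')^m)$, so
\[
\int_{X(a_0)}^{X(R)}\eta(w_0,z_0)\,dx=\theta(f(a_0)+R)^m\int_{a_0}^R(R-r)^{m-1}t_r(a_0,r)\,dr .
\]
Since $t$ is bounded and $t(a_0,a_0)=0$, the part of the last integral over $[a_0,r']$ equals $(R-r')^{m-1}t(a_0,r')+O(r')$. Let $a_0\to0$ and then $r'\to0$. We obtain
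\[
\cT(R)=\tau(0+)+\int_0^R(1-r/R)^{m-1}\tau'(r)\,dr .
\]
This relation multiplies each power $r^\la$, $\la>0$, by $\la B(\la,m)>0$. Comparing expansions gives (i).

(ii) The line $x=0$ is a characteristic of both families, and backward characteristics stay in $0\le x\le Y(t,R)$. In this region, therefore, $-R\le z\le0$ and $w=f(a)$ with $0\le a\le R$. So $w+R\asymp R$, the speeds are bounded, and $Y(t,R)$ exists for all $t<T'$. Integrate $\eta_t+\Phi_x=0$ over $0\le x\le Y(t,R')$. We have $\Phi=-\theta R^{2m-1}$ at $x=0$, and the flux through the right side is $O((R-R')^m)$. Letting $R'\uparrow R$ gives \eqref{balance}.
\end{proof}

\subsection{The sign of the Jacobian}

When $\alpha=1$, the derivative $t^0_r$ vanishes on the sonic curve, so \eqref{crude} does not determine the sign of $t_r$. We need an estimate with small relative errors.

\begin{lemma}\label{L:fine}
Let $\alpha=1$, $\kappa>0$ and $k_0=(1+f_1)^{2m-1}X_1/\theta$. Uniformly in $0<a\le r\le r_0$,
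\begin{align}
t_r&=(1+O(r^\ep))\,\tau'(r)+(1+O(r^\ep))\,k_0a^mr^{m-1}S^{-2m},\label{tr}\\
Q&=(1+O(r^\ep))\,k_0a^{m-1}\Big(\frac rS\Big)^m+(1+O(r^\ep))\,mf'(a)\int_a^r(f(a)+s)^{m-1}\tau'(s)\,ds .\label{Q}
\end{align}
\end{lemma}

\begin{proof}
Let $S_0=f_1a+r$, and let $P^0,Q^0$ correspond to $t^0$. Homogeneity gives $aQ^0=rP^0$, hence $P^0_a=mrP^0/(aS_0)$. Integrating from $a=r$, we find
\be\label{t0}
P^0=k_0a^mr^{m-1}S_0^{-m},\qquad Q^0=k_0a^{m-1}r^mS_0^{-m}.
\ee
Take $\ep\le\nu$ in \eqref{crude}. Fix a small $R$, put $\vartheta=R^{\ep/(m+1)}$, and consider $r\le R$.

For $a\ge\vartheta r$, \eqref{crude} and \eqref{t0} give $P=P^0(1+O(\vartheta))$, $Q=Q^0(1+O(\vartheta))$ and $r^m\tau'=O(\vartheta P^0)$. In particular $Q(a,a/\vartheta)=k_0a^{m-1}(1+O(\vartheta))$.

For $a\le\vartheta r$, integrate the equation for $P$ from $a=0$ and that for $Q$ from $r=a/\vartheta$. This gives $P=P_0+\mathcal KP$, where
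\[
P_0=r^m\tau'(r)+(1+O(\vartheta))\frac{k_0a^m}r,\qquad
\mathcal K\psi=m^2\int_0^a\frac{f'(a')}{S(a',r)}\int_{a'/\vartheta}^r\frac{\psi(a',s)}{S(a',s)}\,ds\,da' .
\]
If $|\psi|\le r^\la$ with $\la>-1$, then $|\mathcal K\psi|\lesssim r^{-1}\int_0^r\vartheta s^\la ds\lesssim\vartheta r^\la$. If $|\psi|\le a^m/r$, then $|\mathcal K\psi|\lesssim\vartheta a^m/r$. We know that $|P|\lesssim r^{m-1}$, so $\mathcal K^nP\to0$ and
\[
P=\sum_{n\ge0}\mathcal K^nP_0=P_0+O(\vartheta)\big(r^{m+\nu-1}+a^m/r\big).
\]
Taking $r=R$ in the two regions proves \eqref{tr}.

Insert \eqref{tr} into \eqref{PQ}. The term containing $\tau'$ gives the second term of \eqref{Q}. The remaining terms differ from $Q^0$ by $O(r^\ep)(a^{m-1}+\int_a^ra^ms^{-2}ds)=O(r^\ep a^{m-1})$.
\end{proof}

\begin{lemma}\label{L:sign}
In the shock-free cases,
\[
t_r\gtrsim r^{\nu-1},\qquad t_a<0,\qquad -C\le w_x\le Cr^{-\nu}.
\]
Where $t\ge T$, we also have $t_r\lesssim r^{\nu-1}$, and $St_r\ge(1-o(1))\nu(t-T)$ as $r\to0$.
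\end{lemma}

\begin{proof}
Let $\alpha=1$. The lower bound for $t_r$ follows from \eqref{tr}. The negative part of the second term of \eqref{Q} is $O(a^{m-1}r^\nu)$. For $m\le1$ this holds because $s^{m-1}\le a^{m-1}$, and for $m>1$ it follows from \eqref{NS}. Hence $Q\gtrsim a^{m-1}$. In both cases it follows that $w_x=f'(a)S^{m-1}/(\theta Q)\ge-C$. Moreover $\tau(r)-t\gtrsim(a/r)^m$, so $t\ge T$ implies $(a/r)^m\lesssim r^\nu$. There $S=r(1+o(1))$, and \eqref{tr} gives the last two claims, because $t\le\tau(r)$.

Let $\alpha<1$ and $W>0$, so that $\nu=\nu_0$ and $f'>0$. Let $(q,1]$, $q\ge0$, be the largest interval of values of $a/r$ on which $P^0,Q^0>0$. Suppose that $q>0$. At $a/r=q$ we then have $t^0>0$, $Q^0>0$ by \eqref{PQ}, and $rt_r^0=\nu t^0-at_a^0>0$, which contradicts maximality. So $q=0$. At $a=0$ we have $t^0_r=\nu\tau_*r^{\nu-1}>0$. By continuity and \eqref{crude}, $t_r\asymp r^{\nu-1}$. Then $Q>0$ by \eqref{PQ}, and $w_x>0$. Also $St_r\ge rt_r\ge\nu t-O(r^{\nu+\ep})$, which gives the last claim because $rt_r\gtrsim r^\nu$.

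It remains to bound $w_x$ from above where $f'(a)>0$. By \eqref{PQ}, $Q\ge G(a)\gtrsim r^{m-1+\nu_0}$ if $a\ge r/2$, and $Q\gtrsim f'(a)r^{m+\nu-1}$ if $a\le r/2$. Both give $w_x\lesssim r^{-\nu}$.
\end{proof}

\section{Connection from the sonic curve to the vacuum boundary}\label{S:int}

In this section $\kappa>0$. In the interior region we label the 2-characteristics by $\om=-w$. Thus $0\le\om\le r$ and $S=r-\om$, and the vacuum is the diagonal. Let $\langle\cdot\rangle$ be the average over $\xi\in(0,1)$ with weight $(\xi(1-\xi))^{m-1}/B(m,m)$, and put
\[
\cP\psi(\om,r)=\big\langle\psi((1-\xi)\om+\xi r)\big\rangle,\qquad \cA\psi(r)=\cP\psi(0,r),\qquad \tilde\psi(s)=\theta s\psi(s)+\int_0^s\psi .
\]
The \emph{interior solution generated by} a function $g$ is
\be\label{Poisson}
t=\cP g,\qquad x=\cP\tilde g-\theta m(\om+r)\cP g .
\ee

\begin{lemma}\label{L:int}
Let $N\ge1$ and $g\in C^{2N+2}(0,r_0]$, with $g(0+)=T$ and $g'(s)=\nu g_*s^{\nu-1}(1+o(1))>0$. Then \eqref{Poisson} solves \eqref{hodo}, and
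\be\label{xint}
x+\theta mr\,t=\cL\cA g(r)-\theta(m-1)\int_0^\om\om't_\om(\om',r)\,d\om' .
\ee
It defines a single-valued solution of \eqref{Eulerh} between the image of $\om=0$ and a vacuum boundary with $\dot b(g(s))=-s$. For $t>T$, the pair $(u,h)$ is $C^N$ up to this boundary, and \eqref{BC}, \eqref{PVB} and \eqref{b} hold.
\end{lemma}

\begin{proof}
We have $\tilde g'=\theta(2mg+sg')$ and $\la_2=-\theta(m\om+(m-1)r)$. With $s=(1-\xi)\om+\xi r$,
\[
x_r-\la_2t_r=\theta\big\langle m(2\xi-1)g-\xi(r-s)g'\big\rangle=-\frac{\theta}{B(m,m)}\int_0^1\pa_\xi\big[(\xi(1-\xi))^mg(s)\big]d\xi=0 .
\]
The other equation follows by symmetry, and \eqref{xint} is derived like \eqref{xext}. These computations do not use the sign of $g'$. At $\om=0$ they give $\cA\tilde g=\cL\cA g$.

Next, $t_r=\langle\xi g'\rangle\asymp r^{\nu-1}$ and $t_\om=\langle(1-\xi)g'\rangle\gtrsim r^{\nu-1}$. So $Y(t,r)$ is defined for $\cA g(r)\le t\le g(r)$. At fixed $t$ these values of $r$ form an interval, on which $Y$ is strictly increasing by \eqref{grad}. The solution is therefore single-valued. By \eqref{grad} and \eqref{EPD},
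\be\label{uxhx}
h_x=\frac14\Big(\frac1{t_\om}+\frac1{t_r}\Big),\qquad u_x=\frac1{2\theta S}\Big(\frac1{t_\om}-\frac1{t_r}\Big)=\frac{t_{\om r}}{2\theta m\,t_\om t_r}.
\ee
On $\om=r=s$ we have $u=-s$, $t=g(s)$ and $x=-\int_0^syg'(y)\,dy$. This gives $\dot b=u$ and \eqref{b}.

Near the diagonal, $t$ and $x$ are even functions of $S$ at fixed $u$. The operator $S^{-1}\pa_S$ maps even $C^n$ functions to even $C^{n-2}$ functions, so $t$ and $x$ are $C^N$ functions of $(u,h)$ up to $h=0$. Their Jacobian with respect to $(u,h)$ is $-4t_\om t_r\ne0$. Hence $(u,h)$ is $C^N$ up to the boundary, where $h_x=1/g'(s)\in(0,\infty)$.
\end{proof}

To match the exterior solution we must solve $\cA g=\tau$. In terms of the Riemann--Liouville integrals $I^m$, we have $r^{2m-1}\cA g=\frac{\Gamma(2m)}{\Gamma(m)}I^m(r^{m-1}g)$. Abel's inversion formula gives, for an integer $n>m$,
\be\label{Abel}
\cA^{-1}\psi=\frac{\Gamma(m)}{\Gamma(2m)}\,r^{1-m}\frac{d^n}{dr^n}I^{n-m}\big(r^{2m-1}\psi\big).
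\ee
For $\psi=\cO(1)$ there are no boundary terms, since $I^{n-m}(r^{2m-1}\psi)=\cO(r^{n+m-1})$. The operator \eqref{Abel} preserves each class $\cO(r^\la)$, $\la\ge0$, and multiplies $r^\la$ by $B(m,m)/B(m+\la,m)$. From now on
\be\label{g}
g=\cA^{-1}\tau,\qquad g(s)=T+g_*s^\nu+\cO(s^{\nu+}).
\ee

\begin{lemma}\label{L:glue}
In the shock-free cases, \eqref{Riemann} and the interior solution generated by \eqref{g} form a continuous solution in $\mathcal D$, with $\mathcal C=Y(\cdot,r_0)$ and $T_1-T$ small. In the gas,
\be\label{bounds}
|u|+c\lesssim r,\quad |u_x|\lesssim r^{-\nu},\quad |h_x|\lesssim r^{1-\nu},\quad t-T\lesssim r^\nu,\quad Y(T,r)\asymp r^{1+\nu},
\ee
and
\be\label{oneside}
\limsup_{t\downarrow T}\ \sup_x\ (t-T)(-u_x)\le\frac1{2\theta\nu}.
\ee
\end{lemma}

\begin{proof}
By \eqref{xext} and \eqref{xint}, the two solutions have the same $t,x,w,z$ on $a=0$ and $\om=0$. So $Y(t,r)$ is continuous on $0\le t\le g(r)$ and strictly increasing in $r$, and $|Y|\lesssim r$. For $t\le T$ it maps $(0,r_0]$ onto $(0,\mathcal C(t)]$. For $T<t\le T_1$ it maps $[g^{-1}(t),r_0]$ onto $[b(t),\mathcal C(t)]$. Thus the solution is single-valued and continuous, and $r\to0$ on approach to $[0,T]\times\{0\}$. The bounds \eqref{bounds} follow from \eqref{grad}, Lemma \ref{L:sign} and \eqref{uxhx}. In \eqref{uxhx} we use the first formula for $u_x$ when $\om\le r/2$, and the second otherwise.

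In \eqref{oneside} only small $r$ matter. In the exterior region the bound follows from Lemma \ref{L:sign}. In the interior region, \eqref{uxhx} shows that replacing $g$ by $T+g_*s^\nu$ changes $(t-T)u_x$ by $o(1)$. We may therefore assume that $\nu(t-T)=\om t_\om+rt_r$. Then
\[
-2\theta\nu(t-T)u_x=1+\frac{\om t_\om^2-rt_r^2}{St_\om t_r}.
\]
The ratio $K=t_\om/t_r$ depends only on $q=\om/r$, and we must show that $K\sqrt q\le1$. Homogeneity and \eqref{EPD} give
\[
q\frac d{dq}\log(K\sqrt q)=\nu-\frac12+m\,\frac{(K-1)(K^{-1}+q)}{1-q}.
\]
The last fraction increases with $K$ and equals $1$ at $K=q^{-1/2}$. So $K\sqrt q$ is strictly increasing wherever it is at least $1$. Since $K(1)=1$, it follows that $K\sqrt q<1$ for $q<1$.
\end{proof}

\begin{remark}\label{R:flat}
The construction can be reversed. Take $g\in C^\infty[0,1]$ with $g(0)=T>0$, and with $g'\ge0$ vanishing exactly at $0$ and on a sequence $s_k\downarrow0$. Put $\tau=\cA g$, $X=\cL\tau$ and $w_0=0$. These are $C^\infty$ data with $c_0'(0)>0$. The simple wave $Y=X(r)-\theta mrt$ satisfies $Y_r\ge\theta r\tau'>0$ for $t\le\tau(r)$. It joins \eqref{Poisson} to form a continuous solution, since $t_\om,t_r>0$ for $\om<r$. By \eqref{uxhx}, $h_x$ is infinite on the boundary at the times $g(s_k)\downarrow T$.
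\end{remark}

\section{Connection across a shock}\label{S:shock}

In this section $\alpha=1$, $\kappa>0$, and \eqref{NS} fails. Thus
\[
f(a)=-f_*a^j(1+\cO(a^{0+})),\qquad f_*>0,\qquad 1\le j<m .
\]
We subtract $T$ from $t$, $\tau$ and $g$. This does not affect \eqref{xext}, \eqref{Poisson} or \eqref{xint}. The exterior solution is denoted by $(t^+,x^+)$.

\subsection{The layer around the sonic curve}

Put
\[
\sigma=\frac{m+\nu-1}{m-j}>1,\qquad d=j\sigma-1>0,\qquad \beta=\frac{m\nu\tau_*}{m+\nu-1},
\]
so that $m(\sigma-1)=\nu+d$. Define $a_*,\om_*>0$ by $\om_*=f_*a_*^j$ and $k_0a_*^m=m\beta\om_*$. We use the variables
\be\label{layer}
a=a_*r^\sigma A,\qquad \om=\om_*r^{1+d}\Omega,\qquad \Lambda(r)=\beta\om_*r^{\nu+d}.
\ee
In this section the symbol $\cO$ also controls all derivatives in $A$ and $\Omega$, on compact subsets of $(0,\infty)$.

\begin{lemma}\label{L:layer}
Let $(t,x)$ be the interior solution generated by \eqref{g}. Then
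\begin{align}
t^+(a,r)&=\tau+\Lambda\big(A^j-A^m+\cO(r^{0+})\big),& (x^++\theta mr\,t^+)(a,r)&=\cL\tau+r\Lambda\,\cO(r^{0+}),\label{plus}\\
t(\om,r)&=\tau+\Lambda\big(\Omega+\cO(r^{0+})\big),& (x+\theta mr\,t)(\om,r)&=\cL\tau+r\Lambda\,\cO(r^{0+}).\label{minus}
\end{align}
If $A_1^{m-j}>j/m$ and $r_0$ is small, the exterior solution is smooth and single-valued on $\{A\ge A_1\}$.
\end{lemma}

\begin{proof}
For $A$ bounded from above, \eqref{Q} gives
\be\label{ata}
-at_a^+=\Lambda\big[(1+O(r^\ep))\,mA^m-(1+O(r^\ep))\,jA^j\big].
\ee
For $q=\om/r\lesssim r^d$ we have $|(\xi+q(1-\xi))^{\nu-1}-\xi^{\nu-1}|\lesssim q^{\min(\nu,1)}\xi^{-1}$, and $\langle\xi^{-1}\rangle<\infty$ because $m>1$. Hence
\[
t_\om=\nu g_*\langle(1-\xi)\xi^{\nu-1}\rangle\, r^{\nu-1}(1+O(r^\ep))=\beta r^{\nu-1}(1+O(r^\ep)).
\]
Integrate these relations from $a=0$ and $\om=0$, and use \eqref{xext} and \eqref{xint}. This gives \eqref{plus} and \eqref{minus} with $O(r^\ep)$ in place of $\cO(r^{0+})$.

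By \eqref{crude}, \eqref{g} and \eqref{hodo}, all derivatives of $t^+,x^+,t,x$ with respect to $\log r,A,\Omega$ are bounded. So every derivative of the four remainders is $O(r^{-1-\nu-d})$, with an exponent independent of the order. Apply the inequality $\|\varphi\|_{C^k}\lesssim\|\varphi\|_{C^0}^{1-k/n}\|\varphi\|_{C^n}^{k/n}$ on boxes of fixed size, with $n$ large. It shows that each derivative is $O(r^{\ep/2})$.

On $\{A\ge A_1\}$ we have $Q\gtrsim a^{m-1}$. For bounded $A$ this follows from \eqref{ata}. For large $A$ it holds because the second term of \eqref{Q} is $O(A^{j-m}a^{m-1})$. Also $t_r^+>0$ by \eqref{tr}. By \eqref{plus}, $t^+$ increases with $r$ along $A=A_1$. So at each time the values of $r$ form an interval, on which $Y$ is strictly increasing.
\end{proof}

The shock changes the generating function of the interior solution. The next lemma controls the effect of this change without loss of derivatives. For noninteger $\ell>0$, let $\|\psi\|_{\ell,\la}$ be the H\"older $C^\ell$ norm of $r^{-\la}\psi$ as a function of $\log r\in(-\infty,\log r_1]$. The constants below do not depend on the small number $r_1$.

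\begin{lemma}\label{L:trace}
Let $\ell>m$ with $\ell,\ell-m\notin\mathbb Z$, and let $\la\ge0$. Then $\|\cA^{-1}\psi\|_{\ell-m,\la}\lesssim\|\psi\|_{\ell,\la}$. Let $\om(r)=\om_*r^{1+d}\Omega(r)\le r/4$, with $\|\log\Omega\|_{\ell,0}\le M$, and put $\cR\psi(r)=\cP\psi(\om(r),r)-\cA\psi(r)$. Then
\[
\|\cR\psi\|_{\ell,\la+d}\le C_M\|\psi\|_{\ell-m,\la}.
\]
\end{lemma}

\begin{proof}
A Fourier multiplier whose symbol has order $-\ell'$ maps $C^\ell(\mathbb R)$ to $C^{\ell+\ell'}(\mathbb R)$ when both orders are positive nonintegers \cite[Chapter VI, \S5.3]{Stein}. Consider
\be\label{conv}
\psi\mapsto\int_0^1\psi(r\xi)(1-\xi)^{\ell'-1}k(\xi)\,d\xi,\qquad \ell'>0,\qquad |(\xi\pa_\xi)^ik|\le C_i\xi^{\ep-1}\ \text{ on }(0,1].
\ee
In the variable $\log r$, after conjugation by $r^\la$, this is a convolution. Its kernel is $y_+^{\ell'-1}$ times a smooth function that decays exponentially with all derivatives, so its symbol has order $-\ell'$. The kernel is one-sided, so $\psi$ may be extended beyond $r_1$ in any bounded way. Thus \eqref{conv} gains $\ell'$ derivatives in our norms, with a bound depending on finitely many $C_i$. Applied to $I^{n-m}$ in \eqref{Abel}, this proves the first claim.

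Let $\chi$ be smooth, with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. In
\[
B(m,m)\,\cP\psi=(r-\om)^{1-2m}\int_\om^r\psi(s)(s-\om)^{m-1}(r-s)^{m-1}ds
\]
insert $1=\chi(s/\om)+(1-\chi(s/\om))$. With $q=\om/r$ we get $B(m,m)\cR\psi=q^mE_1(\om,q)+qE_2(r,q)$, where
\begin{align*}
E_1(\om,q)&=(1-q)^{1-2m}\int_1^3\psi(\om\xi)(\xi-1)^{m-1}(1-q\xi)^{m-1}\chi(\xi)\,d\xi,\\
E_2(r,q)&=\int_0^1\psi(r\xi)(1-\xi)^{m-1}k(\xi,q)\,d\xi,\\
k(\xi,q)&=q^{-1}\xi^{m-1}\big[(1-q)^{1-2m}(1-q/\xi)^{m-1}(1-\chi(\xi/q))-1\big].
\end{align*}
The bracket is $O(q/\xi)$, together with all its derivatives by $\xi\pa_\xi$ and $q\pa_q$. So $k$ and these derivatives of $k$ are $O(\xi^{m-2})$, uniformly in $q\le\frac14$. Since $m>1$, every $(q\pa_q)^iE_2$ has the form \eqref{conv} with $\ell'=m$. The same bound applies to $(q\pa_q)^iE_1$, whose kernel is reflected and compactly supported.

Hence $\om^{-\la}E_1$ and $r^{-\la}E_2$ are bounded in $C^\ell$ by $C\|\psi\|_{\ell-m,\la}$, as functions of the logarithms of their two arguments. These bounds survive the substitution $\om=\om(r)$, because $\ell>1$ and $r\pa_r\log\om$ is bounded in $C^{\ell-1}$. Finally, $q^m\om^\la$ and $qr^\la$ are bounded in $\|\cdot\|_{\ell,\la+d}$.
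\end{proof}

\subsection{Fitting the shock}

We parametrize the shock by the value of $r$ on its left. The left state is $(w,z)=(-\om,-r)$ and the right state is $(f(a),-\hat r)$. Put $S=r-\om$ and $J=(-\om-f(a))/S$.

We recall the standard facts on weak shocks \cite[Chapter 8]{Dafermos}. The 2-Hugoniot curve is smooth, $z$ changes along it at third order, and the shock speed $V$ is the mean of the two values of $\la_2$ up to second order. By Galilean and scaling invariance, the Rankine--Hugoniot conditions therefore read
\be\label{RH}
\hat r=r+SJ^3H_1(J),\qquad V=\la_2^++SJ\big(\tfrac12\theta m+JH_2(J)\big),
\ee
with $H_1,H_2$ smooth near $0$. Here $\la_i^+$ are the speeds of the right state. For small $J>0$ the shock satisfies the Lax and energy inequalities.

Define $A_0$ and $\Omega_0$ by
\[
A_0^{m-j}=\frac{2j}{m+j}\in\Big(\frac jm,1\Big),\qquad \Omega_0=A_0^j-A_0^m>0 .
\]

\begin{lemma}\label{L:shock}
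Let $\ell>m+2$ with $\ell,\ell-m\notin\mathbb Z$. There are $\la,r_1>0$ and functions $A,\Omega,g_1$ on $(0,r_1]$ with
\[
\|A-A_0\|_{\ell,\la}+\|\Omega-\Omega_0\|_{\ell,\la}+\|g_1\|_{\ell-m,\nu+d+\la}<\infty
\]
such that, with \eqref{layer} and \eqref{RH}, the interior solution $(t^-,x^-)$ generated by $g+g_1$ satisfies
\be\label{match}
(t^-,x^-)(\om,r)=(t^+,x^+)(a,\hat r),\qquad \frac d{dr}\,x^+(a,\hat r)=V\frac d{dr}\,t^+(a,\hat r).
\ee
\end{lemma}

\begin{proof}
Write $g_1=\cA^{-1}(\Lambda\Theta)$ and $D=r\frac d{dr}$. As functions of $(r,A,\Omega)$,
\[
J=\om_*r^d\big(A^j-\Omega+\cO(r^{0+})\big),\qquad \hat r=r\big(1+\cO(r^{3d})\big).
\]
Since $t^+=\cO(r^\nu)$ and $x^+=\cO(r^{1+\nu})$ in the layer, \eqref{plus} remains true when $t^+$ and $x^+$ are evaluated at $(a,\hat r)$.

By \eqref{Poisson}, $g_1$ contributes $\Lambda\Theta+\cR g_1$ to $t^-$. Since $\cA\tilde g_1=\cL\cA g_1$, it contributes
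\[
\cL(\Lambda\Theta)+\cR\tilde g_1-\theta m\om(\Lambda\Theta+\cR g_1)
\]
to $x^-+\theta mr\,t^-$. By Lemma \ref{L:layer}, the first condition in \eqref{match} is thus equivalent to
\be\label{sys12}
\Omega+\Theta=A^j-A^m+N_1,\qquad \cL(\Lambda\Theta)=r\Lambda N_2,
\ee
where
\[
N_1=\cO(r^{0+})-\frac{\cR g_1}\Lambda,\qquad N_2=\cO(r^{0+})-\frac{\cR\tilde g_1-\theta m\om(\Lambda\Theta+\cR g_1)}{r\Lambda}.
\]
By \eqref{hodo}, the second condition is
\[
(V-\la_1^+)(-at_a^+)\,D\log a=(V-\la_2^+)\,\hat rt_r^+\,D\log\hat r .
\]
Here $V-\la_1^+=\theta r(1+\cO(r^{0+}))$. Differentiating \eqref{plus} gives $\hat rt_r^+=\nu\tau_*r^\nu(1+\cO(r^{0+}))$ and $-at_a^+=\Lambda(mA^m-jA^j+\cO(r^{0+}))$. For $(A,\Omega)$ near $(A_0,\Omega_0)$ the condition becomes
\be\label{sys3}
\sigma+D\log A=\frac{\sigma(m-j)}2\,\frac{A^j-\Omega}{mA^m-jA^j}+N_3,
\ee
where $N_3=\cO(r^{0+})+\cO(r^{0+})DA+\cO(r^{0+})D\Omega$.

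Without the terms $N_i$, equations \eqref{sys12} and \eqref{sys3} have the constant solution $(A,\Omega,\Theta)=(A_0,\Omega_0,0)$. In the unknowns $y_1=\log(A/A_0)$, $y_2=\Omega-A^j+A^m$ and $y_3=\Theta$, the full system is
\be\label{fixed}
\begin{gathered}
y_3=\Lambda^{-1}\cL^{-1}(r\Lambda N_2),\qquad y_2+y_3=N_1,\\
Dy_1+\sigma(m+j)y_1+\sigma A_0^{-m}y_2=N_3+N_4,
\end{gathered}
\ee
where $N_4$ is a smooth function of $(y_1,y_2)$ that vanishes to second order at $0$. This system is triangular. Its linear part is inverted by
\[
\cL^{-1}\psi=\frac1\theta\Big(\frac\psi r-\frac{m-1}{r^m}\int_0^rs^{m-2}\psi\,ds\Big),\qquad (D+\sigma(m+j))^{-1}\psi=\int_0^1\psi(r\xi)\xi^{\sigma(m+j)-1}d\xi .
\]
The second operator gains one derivative. Let $\mathcal M(y)$ be the resulting solution of \eqref{fixed} when the $N_i$ are evaluated at $y$.

Choose $\la>0$ such that $2\la\le d$ and all the terms $\cO(r^{0+})$ above are $\cO(r^{2\la})$. Let $\mathcal B=\{\|y\|_{\ell,\la}\le1\}$. For $y\in\mathcal B$, the pair $(A,\Omega)$ is within $O(r_1^\la)$ of $(A_0,\Omega_0)$. The first part of Lemma \ref{L:trace} gives
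\[
\|g_1\|_{\ell-m,\nu+d+\la}+\|\tilde g_1\|_{\ell-m,1+\nu+d+\la}\lesssim1 .
\]
The second part, together with the form of $N_3$ and $N_4$, then gives
\[
\|N_1\|_{\ell,2\la}+\|N_2\|_{\ell,2\la}+\|N_3\|_{\ell-1,2\la}+\|N_4\|_{\ell,2\la}\lesssim1 .
\]
Hence $\|\mathcal M(y)\|_{\ell,\la}\lesssim r_1^\la$, and $\mathcal M$ maps $\mathcal B$ into itself for small $r_1$.

The set $\mathcal B$ is convex, and it is compact for the norm $\|\cdot\|_{\ell',\la/2}$, where $\ell'$ is slightly smaller than $\ell$. If a sequence in $\mathcal B$ converges in this norm, the corresponding functions $g_1$ converge uniformly by Lemma \ref{L:trace}. The images under $\mathcal M$ then converge pointwise by dominated convergence, and hence in norm by compactness. Schauder's theorem provides a fixed point.
\end{proof}

\section{Proofs of the main results}\label{S:proof}

We return to the original time variable.

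\subsection{Proof of Theorems \ref{main} and \ref{instant}}

If $\kappa<0$, then $\cT(R)<T$ for small $R$. The left side of \eqref{balance} is nonnegative, so no classical solution exists on $[0,T)\times[0,\infty)$. From now on $\kappa>0$.

\emph{The shock-free cases.} Take the solution of Lemma \ref{L:glue}. Lemma \ref{L:int} and \eqref{bounds} give \eqref{PVB}, \eqref{b} and the stated regularity. The solution is locally Lipschitz in the gas, so it conserves mass, momentum and energy there. These densities and their fluxes tend to zero at the $C^1$ curve $x=b(t)$, so it is an entropy solution in $\mathcal D$. This proves Theorem \ref{instant} and Theorem \ref{main}(3).

\emph{The case of a shock.} Apply Lemma \ref{L:shock} with $\ell>m+2N+2$. For small $r$, the function $g+g_1$ satisfies the hypotheses of Lemma \ref{L:int}, which gives \eqref{PVB} and \eqref{b}. Along the curve \eqref{match}, $t=\tau(r)+O(r^{\nu+d})$, and this relation may be differentiated. So the curve is a graph over $t>T$ that issues from $(T,0)$, and its speed is $V$.

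The curve lies in the part $0<\om<r$ of the interior solution. It also lies in the part $A>A_1$ of the exterior solution, if we fix $A_1<A_0$ as in Lemma \ref{L:layer}. We use the interior solution between $b(t)$ and the curve. We use the exterior solution to the right of the curve and for $t\le T$. Since $Y$ is increasing in $r$ on both sides, the result is single-valued. By \eqref{RH} the jump conditions hold. Moreover $J=\om_*A_0^mr^d(1+o(1))$ is small and positive, so the shock is admissible. The jump of $w$ is $SJ\asymp r^{j\sigma}\asymp(t-T)^{j\sigma/\nu}$, as stated. As before, we obtain an entropy solution.

To see that the shock cannot be avoided, fix a small $R$. By \eqref{ata}, $Q$ changes sign in $0<a\le r\le R$. Let $a_1>0$ be the largest value of $a$ at a zero of $Q$ in this triangle. Then \eqref{Riemann} maps $a_1<a\le r\le R$ diffeomorphically onto a domain of determinacy of $(X(a_1),X(R)]$. There $\rho$ is bounded below, and $t\le T+O(R^\ep)$ by \eqref{crude}. By local uniqueness, any continuous solution that is locally Lipschitz in $\{\rho>0\}$ agrees with \eqref{Riemann} on this domain. But $w_x=f'S^{m-1}/(\theta Q)$ is unbounded on it. Letting $R\to0$ completes the proof of (4), and (2) is now proved in both cases.

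\emph{Property (1).} By \eqref{t0}, $t^0$ is a function of $a/r$ that decreases strictly from $T$ to $0$. Fix $t<T$ and let $r\to0$. By \eqref{crude}, $a/r$ tends to a limit $q(t)>0$, locally uniformly in $t$, and $q(t)\to0$ as $t\uparrow T$. By \eqref{grad}, $w_x$ and $z_x$ extend continuously to $x=0$, and $-z_x(t,0)\asymp q(t)^{-m}$. Also $Y_r\gtrsim r^\nu$ by \eqref{tr}, so $|u|+c\lesssim r\lesssim x^{1/(1+\nu)}$.

\emph{Property (5).} Let $r\asymp\varrho$ and $|t-T|\lesssim\varrho^\nu$. In the exterior region $t^0\to T$, so $a/r\to0$ and $w=o(\varrho)$. Moreover $\int_0^a|t_a|\lesssim\varrho^\nu$, where we use \eqref{ata} if there is a shock. Hence the integral in \eqref{xext} is $o(\varrho^{1+\nu})$, and the rescaled exterior solution tends to the simple wave
\[
w=0,\qquad z=-r,\qquad x=\theta\tau_*\frac{m+\nu}{1+\nu}\,r^{1+\nu}-\theta mr\,t,\qquad t\le\tau_*r^\nu .
\]
The rescaled interior solution tends to the one generated by $g_*s^\nu$. If there is a shock, it tends to the sonic curve $t=\tau_*r^\nu$ and its jump tends to zero. The limit of $Y$ is strictly increasing in $r$, so convergence in $(t,r)$ implies convergence in $(t,x)$.

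The limit is self-similar. For $\ga<3$ its simple wave is that of \cite{JLM1} with $1/\mu=1+1/\nu$. Its interior profile reaches a physical vacuum, and by \cite[Lemmas 4.5 and 4.7]{JLM1} exactly one trajectory of the self-similar system does so. Hence the limit is the solution constructed there. \qed

\subsection{Proof of Corollary \ref{cor}}

Differentiating the characteristic flows at $x=0$ shows that $W(t)=w_x(t,0)$ and $Z(t)=z_x(t,0)$ solve
\[
\dot W=-\theta\big(mW+(m-1)Z\big)W,\qquad \dot Z=-\theta\big((m-1)W+mZ\big)Z .
\]
If $W>Z\ge0$ initially, both stay nonnegative, and $W+Z$ decreases because $|m-1|<m$. So blowup forces $Z(0)<0$, and \eqref{H} holds with $\alpha=1$. The solution with the linear data $(Wx,Zx)$ has the same boundary slopes. It is given by $t^0$, and by \eqref{t0} it blows up exactly at time $T$. Hence $T'=T$.

Let $x_R>0$ be such that $|z|\le R/2$ for $x\le x_R$ and $t<T$. Then \eqref{balance} gives
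\[
\cT(R)-T\gtrsim x_R/R .
\]
Under the H\"older bound we can take $x_R\gtrsim R^{1/\ep}$. So the expansion of $\cT-T$ has a nonzero term, and its leading coefficient is positive. For analytic data $\cT$ is analytic at $0$, and the inequality $\cT(R)>T$ gives the same conclusion. By local uniqueness of $C^1$ solutions, the solution of Theorem \ref{main} agrees with the given one for $t<T$. \qed

\subsection{Proof of Theorem \ref{unique}}

Let $(\bar u,\bar h)$ be the constructed solution and let $(\rho,u)$ be an entropy solution with the same data. For a Lipschitz pair $(v,k)$ with $v$ and $k_+$ bounded, put $\tilde\rho=k_+^{1/(\ga-1)}$, $\tilde p=p(\tilde\rho)$ and
\[
E=\tfrac12\rho(u-v)^2+E_p,\qquad E_p=\tfrac1\ga\rho^\ga-k\rho+\tilde p\ge0 .
\]
We allow $k<0$, and there $E_p\ge\rho|k|$. Add to the energy inequality the mass equation times $\frac12v^2-k$ and the momentum equation times $-v$. Since $d\tilde p=\tilde\rho\,dk$, this gives
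\be\label{rel}
\begin{split}
E_t+\big(uE+(u-v)(p-\tilde p)\big)_x\le{}&-v_x\big(\rho(u-v)^2+(\ga-1)E_p\big)\\
&-\rho(u-v)R_1-(\rho-\tilde\rho)R_2,
\end{split}
\ee
where $R_1=v_t+vv_x+k_x$ and $R_2=k_t+vk_x+(\ga-1)kv_x$. We have $|p-\tilde p|\lesssim\sqrt{\rho E_p}$ if $\tilde\rho/2\le\rho\le2\tilde\rho$, and $|p-\tilde p|\lesssim E_p$ otherwise. So the flux in \eqref{rel} is $O(E)$, and it contributes at most $C\mathcal E$ to the derivative of $\mathcal E=\int Ee^{-|x|}dx$. We evaluate $\mathcal E$ only at Lebesgue times of the entropy solution.

\emph{Step 1: the growth rate.} Extend $(\bar u,\bar h)$ to the vacuum by zero for $t\le T$, and by
\[
\bar u=\dot b(t),\qquad \bar h=-\ddot b(t)(x-b(t))\le0\qquad\text{for }t>T,\ x\le b(t).
\]
Take $(v,k)=(\bar u,\bar h)$. Before any time $T'<T$ this pair is Lipschitz and $R_1=R_2=0$. By Gronwall's inequality the two solutions agree up to time $T$. We now shift time so that $T=0$.

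For $t>0$ we still have $R_1=0$. Also $R_2=0$ in the gas, and $R_2=(\dddot b/\ddot b)\bar h$ in the vacuum, where
\[
\frac{\dddot b}{\ddot b}=-\frac{g''}{(g')^2}=\frac{1-\nu+o(1)}{\nu t}.
\]
With \eqref{oneside}, the right side of \eqref{rel} is at most $(\max(2m-1,1)+o(1))E/(\nu t)$. Since $\max(2m-1,1)<2m$,
\be\label{growth}
\mathcal E(t)\le C(t/t_0)^{2m/\nu}\mathcal E(t_0)\qquad\text{for }0<t_0<t .
\ee

\emph{Step 2: smallness at time $t_0$.} Put $\varrho=t_0^{1/\nu}$ and $\Delta=Lt_0\varrho$, with $L$ a large constant. By \eqref{bounds} and $|Y_t|\lesssim r$, for $0\le t\le t_0$ we have $b(t)\ge-\Delta$, $r\ge\varrho$ in $x\ge\Delta$, and $r\lesssim\varrho$ in the gas where $x\le2\Delta$. At time $t_0$ we have $r\gtrsim\varrho$ throughout the gas.

Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. On $[0,t_0]$ we use the pair
\[
(v,k)(t,x)=\chi(x/\Delta)\,(\bar u,\bar h)(t_0,x)+(1-\chi(x/\Delta))\,(\bar u,\bar h)(t,x),
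\]
and we call its weighted relative energy $\mathcal E_1$. By \eqref{bounds} and \eqref{Eulerh},
\[
|v_x|\lesssim1/t_0,\qquad |R_1|\lesssim\varrho/t_0,\qquad |R_2|\lesssim\varrho^2/t_0,
\]
and $R_1=R_2=0$ for $x\ge2\Delta$. Moreover $|v|^2+|k|\lesssim\varrho^2$ for $|x|\le2\Delta$, and $-k\gtrsim\varrho^2$ for $x\le-2\Delta$. Distinguishing whether or not $\rho^{\ga-1}$ exceeds a large multiple of $\varrho^2$, we get
\[
(\rho+\tilde\rho)\varrho^2\lesssim E+\varrho^{2m+1}\mathbf 1_{\{|x|\le2\Delta\}}\qquad\text{for }x\le2\Delta .
\]
So \eqref{rel} gives $\mathcal E_1'\lesssim t_0^{-1}(\mathcal E_1+\Delta\varrho^{2m+1})$. Also $\mathcal E_1(0)\lesssim\Delta\varrho^{2m+1}$. The two pairs coincide at time $t_0$, and therefore
\[
\mathcal E(t_0)=\mathcal E_1(t_0)\lesssim\Delta\varrho^{2m+1}\lesssim t_0^{1+(2m+2)/\nu}.
\]
Inserting this in \eqref{growth} and letting $t_0\to0$ gives $\mathcal E=0$. \qed

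\end{document}
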